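\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{cited}{Theorem}
\renewcommand{\thecited}{\Alph{cited}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\pk}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\indic}[1]{\mathbf{1}_{\{#1\}}}
\DeclareMathOperator{\CR}{CR}
\numberwithin{equation}{section}

\title{Thick points of random walk on planar percolation clusters}
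\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Erd\H{o}s--Taylor problem for random walk on a supercritical percolation cluster of $\Z^2$, and more generally among i.i.d.\ conductances with values in $\{0\}\cup[\lambda,1]$. For every $p>1/2$ and almost every environment, we find the first-order asymptotics of the maximal local time. At every fixed fraction of the maximum, we identify all scaling limits of the set of thick points in terms of Brownian multiplicative chaos.

The answer depends on a critical thickness $a_c$ determined by the environment. The $a$-thick points converge to the chaos of parameter $a$ when $a<\min(a_c,2)$. If $a_c<2$, then along suitable scales the parameter of the chaos freezes at $a_c$, and the maximum exceeds the value predicted by homogenisation. Both cases occur. The proof rests on Jego's idea of identifying the chaos from the first moments of thick points created jointly by independent pieces of trajectory.
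\end{abstract}

\tableofcontents

\section{Introduction and main results}

Erd\H{o}s and Taylor \cite{ET} asked how often a planar random walk visits its most visited site. Their conjecture for simple random walk on $\Z^2$ was proved by Dembo, Peres, Rosen and Zeitouni \cite{DPRZ}, who also found the exponent governing the number of thick points, the sites whose local time is a given fraction of the maximum. Other proofs and extensions appear in \cite{Rosen05,BR,JegoGFF}. On the Brownian side, thick points carry random measures known as Brownian multiplicative chaos \cite{BBK,AHS,JegoBMC}, and the centred maximum is tight \cite{Rosen23}. Jego \cite{Jego} characterised these measures and showed that they are the scaling limit of the thick points of simple random walk.

Much less is known when the medium is disordered. Random walk on a supercritical percolation cluster converges to Brownian motion \cite{BB,MP,ABDH}, and its Green function has been homogenised with a polynomial rate by Dario and Gu \cite{DG}. However, a box of side $N$ contains dead ends whose resistance is of order $\log N$; see \cite{Abe}. This is as large as the resistance of the whole box. The general criterion of \cite{JegoGFF} asks for uniform control of the Green function on the diagonal, and therefore does not apply. To our knowledge, even the leading order of the maximal local time on the cluster was unknown, and no scaling limit of thick points had been obtained in a random environment. The closest result concerns the Gaussian free field on the cluster, whose maximum was shown by Schweiger and Zeitouni \cite{SZ} to converge in law when $p$ is close to $1$. The tail of the resistance plays a central role there too.

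This paper answers both questions for every $p>1/2$. We first state the scaling limit, and then its consequences for the maximum.

\subsection{Scaling limit of thick points}

Let $(c_e)$ be i.i.d.\ conductances on the edges of $\Z^2$, with law $\PP$ and values in $\{0\}\cup[\lambda,1]$, where $\lambda\in(0,1]$. An edge is open if $c_e>0$. We assume that $p:=\PP(c_e>0)>1/2$ and denote by $\Cc$ the infinite open cluster. Bernoulli percolation is the case $\lambda=1$, and the uniformly elliptic model is the case $p=1$.

Let $X$ be the walk that jumps from $x$ to $y$ at rate $c_{xy}$. Its law in a fixed environment is $P_x$, and $P=P_0$. ``Almost every environment'' always refers to $\PP(\,\cdot\mid 0\in\Cc)$. Fix a Jordan domain $D\ni0$ bounded by finitely many analytic arcs, and let $\ell_x$ be the time spent at $x$ before $X$ leaves $ND$.

Let $R_\rho(x)$ be the effective resistance between $x$ and the complement of the open disc $B(x,\rho)$. By \cite{DG}, there is a deterministic $g>0$ such that
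\[
Q_x:=\lim_{\rho\to\infty}\big(R_\rho(x)-g\log\rho\big)
\]
exists for all $x\in\Cc$. Given $N$ and a level $t\geq0$, we set for $x\in\Cc$
\begin{equation}\label{eq:weights}
\gamma_x:=\max(1,g\log N+Q_x),\qquad w_x:=\frac{g}{\gamma_x}e^{-t/\gamma_x},\qquad a_x:=\frac{gt}{\gamma_x^2},
\end{equation}
and $w_x:=0$ for $x\notin\Cc$. Up to a macroscopic factor, $w_x$ is the probability that $\ell_x\geq t$. The number $a_x$ is the thickness that the trajectory needs around $x$ for this to happen. Define
\[
m_N(t):=N^2\,\EE[w_0],\qquad \pi_{N,t}:=\frac{\EE[w_0\,\delta_{a_0}]}{\EE[w_0]}.
\]
Both are deterministic. Let $\Mc^a$, $a\in(0,2)$, be the chaos measures of a Brownian motion $W$ started at $0$ and stopped on leaving $D$; see Section \ref{sec:BMC}. Let $X^N$ be the diffusively rescaled walk of Theorem \ref{th:QIP}.

\begin{theorem}\label{th:main}
Let $N$ range over an infinite set of integers, and let $t_N$ be levels such that, for some $\eps\in(0,1)$,
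\begin{equation}\label{eq:H}
t_N\geq\eps\log^2N\qquad\text{and}\qquad m_N(t_N)\geq N^\eps .
\end{equation}
Set
\[
\mu_N:=\frac1{m_N(t_N)}\sum_{x\in\Cc}\indic{\ell_x\geq t_N}\,\delta_{x/N}.
\]
The laws $\pi_{N,t_N}$ are tight, and their limit points are carried by a compact subset of $(0,2)$. For almost every environment, along any subsequence on which $\pi_{N,t_N}\to\pi$,
\[
(X^N,\mu_N)\longrightarrow\Big(W,\int\Mc^a\,\pi(da)\Big)
\]
in distribution under $P$, for the Skorokhod topology and the topology of weak convergence on $\overline D$.
\end{theorem}

\subsection{The most visited site and a phase transition}

For large $N$, let $t_N^*$ be the unique solution of $m_N(t)=1$. We will see that \eqref{eq:H} holds, for large $N$, when $t_N=\theta t_N^*$ with $\theta\in(0,1)$. Define
\begin{equation}\label{eq:ac}
a_c:=g\,\liminf_{s\to\infty}\frac{-\log\PP(0\in\Cc,\,Q_0>s)}{s},
\qquad
a_*:=\begin{cases}2&\text{if }a_c\geq2,\\[2pt] \dfrac{(2+a_c)^2}{4a_c}&\text{if }a_c<2.\end{cases}
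\end{equation}

\begin{theorem}\label{th:max}
For almost every environment, $\max_x\ell_x/t_N^*\to1$ in $P$-probability. Moreover,
\[
2\leq\liminf_{N\to\infty}\frac{t_N^*}{g\log^2N}\leq\limsup_{N\to\infty}\frac{t_N^*}{g\log^2N}=a_*.
\]
\end{theorem}

Thus the homogenised prediction $\max_x\ell_x\sim2g\log^2N$ is correct if and only if $a_c\geq2$. The thick points undergo a matching transition.

\begin{corollary}\label{cor:phases}
Let $t_N=ag\log^2N$. The following holds for almost every environment.
\begin{enumerate}
\item[(i)] If $0<a<\min(a_c,2)$, then in distribution under $P$,
\[
\frac{\log N}{N^{2-a}}\sum_{x\in\Cc}\indic{\ell_x\geq t_N}\,\delta_{x/N}\longrightarrow\EE\big[e^{aQ_0/g};\,0\in\Cc\big]\,\Mc^a .
\]
\item[(ii)] If $a_c<2$ and $a_c<a<a_*$, there is a deterministic sequence of integers $N$ along which
\[
m_N(t_N)=N^{2+a_c-2\sqrt{aa_c}+o(1)}\qquad\text{and}\qquad\mu_N\longrightarrow\Mc^{a_c}\ \text{ in distribution}.
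\]
If the lower limit in \eqref{eq:ac} is a limit, the full sequence can be used.
\end{enumerate}
\end{corollary}

In (ii) the limit does not depend on $a$. Raising the level selects deeper dead ends, and leaves the macroscopic behaviour of the trajectory unchanged. When $c_e\equiv1$, (i) is the scaling limit of \cite[Theorem 1.1]{Jego}, which we do not use. The next result shows that both phases exist.

\begin{proposition}\label{prop:ac}
\begin{enumerate}
\item[(i)] For every $p>1/2$, $a_c>0$.
\item[(ii)] If $p=1$, then $a_c=\infty$. For fixed $\lambda$, $a_c\to\infty$ as $p\to1$, uniformly in the law of the conductances.
\item[(iii)] Let $c_e$ equal $1,\lambda,0$ with probabilities $3/4,1/8,1/8$. If $\lambda$ is small enough, then $a_c<2$ and $\liminf t_N^*/(g\log^2N)>2$.
\end{enumerate}
\end{proposition}

In particular, Corollary \ref{cor:phases}(i) covers all $a\in(0,2)$ for uniformly elliptic conductances and for Bernoulli percolation with $p$ close to $1$.

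\begin{remark}
We do not prove that the lower limit in \eqref{eq:ac} is a limit. Theorem \ref{th:main} and the asymptotics $\max_x\ell_x\sim t_N^*$ do not depend on this. We also do not know whether $a_c<2$ for Bernoulli percolation with $p$ close to $1/2$, and we do not study the fluctuations of the maximum.
\end{remark}

\subsection{Brownian multiplicative chaos: background}\label{sec:BMC}

For a simply connected domain $O$, we write $\CR(x,O)$ for the conformal radius, $H^O$ for the Poisson kernel, and $G^O$ for the Green function, normalised so that $G^O(x,y)\sim-\log|x-y|$. If $L_{x,r}$ is the local time of $W$ on the circle $\partial B(x,r)$ before leaving $D$, then $\Mc^a$ is the limit in probability, as $r\to0$, of
\begin{equation}\label{eq:defM}
|\log r|\,r^{-a}\,\indic{L_{x,r}\geq2ar|\log r|^2}\,dx .
\end{equation}
The following facts are taken from \cite{JegoBMC} and from \cite[Corollary 1.2, Theorem 1.5, Propositions 1.4, 1.6 and 1.7]{Jego}. The decomposition in (ii) is also recalled in the introduction of \cite{ABJL}.

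\begin{cited}\label{th:BMC}
Let $a\in(0,2)$.
\begin{enumerate}
\item[(i)] Almost surely, $\Mc^a$ has no atom and $0<\Mc^a(D)<\infty$. Its mean is $\CR(x,D)^aG^D(0,x)\,dx$. The family $(\Mc^a)$ has a version that is jointly measurable in $a$.
\item[(ii)] Consider $n$ independent Brownian paths in a disc $O$, the $j$-th one started at $z_j$ and conditioned to exit at $z_j'$, the $z_j'$ being distinct. If \eqref{eq:defM} is formed with the sum of their local times, its limit is $\sum_{\varnothing\neq J\subset\{1,\dots,n\}}\Mc^a_J$. Here $\Mc_J^a$ is the multipoint measure of the paths indexed by $J$. The mean of this sum is $\Psi_a(x)\,dx$, where
\begin{equation}\label{eq:Psi}
\Psi_a(x):=\CR(x,O)^a\sum_{J\neq\varnothing}\frac{a^{|J|-1}}{(|J|-1)!}\prod_{j\in J}G^O(z_j,x)\frac{H^O(x,z_j')}{H^O(z_j,z_j')}.
\end{equation}
\end{enumerate}
\end{cited}

\subsection{Outline of proofs}

The uniqueness argument of \cite{Jego}, related to that of \cite{BL} for the free field, runs as follows. Cut the trajectory into pieces that are independent given a skeleton. If the measure splits into small independent contributions, it is close to its conditional expectation. That expectation is the multipoint first moment \eqref{eq:Psi}. The argument needs no coupling between the walk and Brownian motion at fine scales, which makes it suitable for a random medium.

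We use this argument, but not the axioms of \cite{Jego} themselves. They would require convergence for each prescribed exit point, which is awkward on a cluster. Instead we cut along finitely many disjoint discs, and only control typical exit points. The conditional probability that $x$ is thick then factorises as $w_x\Psi_{a_x}(x/N)$. The environment enters only through $(w_x,a_x)$, and these variables can be averaged.

Section \ref{sec:env} contains the estimates on the environment. Section \ref{sec:limit} proves Theorem \ref{th:main}, assuming a truncated second moment bound that is established in Section \ref{sec:UI}. The truncation by excursion counts is in the spirit of \cite{DPRZ,Ber,JegoBMC}. The new difficulty is that the weights $w_x$ vary by powers of $N$ from site to site. Section \ref{sec:max} treats the maximum and the two phases, and Appendix \ref{app} proves Proposition \ref{prop:ac}.

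\subsection{Some notations}

For a bounded set $U\subset\R^2$, $\tau_U$ is the exit time of $X$ from $U$. We write $G_U(z,x)$ for the expected time spent at $x$ before $\tau_U$ under $P_z$, and $H_U(z,z'):=P_z(X_{\tau_U}=z')$. The function $G_U$ is symmetric and $R_\rho(x)=G_{B(x,\rho)}(x,x)$. Under $P_x$, the time spent at $x$ before $\tau_U$ is exponential with mean $G_U(x,x)$ and independent of $X_{\tau_U}$. Harmonicity on $\Cc$ refers to the generator $\mathcal L$ of $X$. Constants $c,C$ may change from line to line and never depend on $N$.

We use two results on homogenisation.

\begin{cited}[\cite{ABDH}]\label{th:QIP}
There is a constant $v>0$ such that, for almost every environment, $X^N:=(N^{-1}X_{vN^2s})_{s\geq0}$ converges under $P$ to standard planar Brownian motion.
\end{cited}

\begin{cited}[\cite{DG}, elliptic Green function in dimension two]\label{th:DG}
There are constants $g,\alpha,C>0$ and, for $x\in\Cc$, translation covariant random variables $Q_x\in\R$, $M_x\geq1$ and functions $\pk_x:\Cc\to\R$ such that $\pk_x(x)=0$, $\mathcal L\pk_x=\mathbf 1_{\{x\}}$,
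\[
\PP(x\in\Cc,\,M_x>r)\leq Ce^{-r^\alpha/C},
\]
and
\[
\big|\pk_x(y)-g\log|y-x|-Q_x\big|\leq|y-x|^{-1/2}\qquad\text{for all }y\in\Cc\text{ with }|y-x|\geq M_x.
\]
\end{cited}

We also use that the following two events have probability at most $Ce^{-cr}$ \cite{Grimmett}: that $B(0,r)$ misses $\Cc$, and that $0$ belongs to a finite cluster of diameter at least $r$.

\section{Estimates on the environment}\label{sec:env}

By optional stopping,
\begin{equation}\label{eq:Green}
G_U(z,x)=E_z[\pk_x(X_{\tau_U})]-\pk_x(z).
\end{equation}
Hence, for $x\in\Cc$,
\begin{equation}\label{eq:R}
|R_\rho(x)-g\log\rho-Q_x|\leq C\rho^{-1/2}\ \text{ for }\rho\geq M_x,\qquad\text{and}\qquad Q_x\geq-g\log M_x-C.
\end{equation}
By Proposition \ref{prop:ac}(i), we can fix $A$ such that $\PP(0\in\Cc,\gamma_0>A\log N)\leq N^{-10}$ for large $N$. Since $w_0\leq g$, it follows that
\begin{equation}\label{eq:slope}
m_N(t')\leq e^{-(t'-t)/(A\log N)}m_N(t)+gN^{-8},\qquad0\leq t\leq t'.
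\end{equation}
By the Borel--Cantelli lemma, almost surely for all large $N$, every disc of radius $\log^2N$ centred in $B(0,N^2)$ meets $\Cc$, and every $x\in\Cc\cap B(0,N^2)$ satisfies
\begin{equation}\label{eq:good}
M_x\leq(\log N)^C,\qquad(1-o(1))\,g\log N\leq\gamma_x\leq A\log N .
\end{equation}
All quenched statements below concern such environments.

\subsection{Green function and Poisson kernel}

\begin{lemma}\label{lem:small}
Fix $\delta>0$. The following holds uniformly in $y\in\Cc\cap B(0,N^{3/2})$ and $N^\delta\leq r\leq N^{3/2}$, with $U=B(y,r)$.
\begin{enumerate}
\item[(i)] $G_U(y,y)=\gamma_y+g\log(r/N)+o(1)$. If $z\in\Cc\cap U$ and $|z-y|\geq N^{\delta/2}$, then $G_U(z,y)=g\log(r/|z-y|)+o(1)$.
\item[(ii)] If $h\geq0$ is harmonic in $U$ and $s\leq1/8$, then $h(z)\leq(1+Cs+o(1))h(z')$ for all $z,z'\in\Cc\cap B(y,sr)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{eq:Green}, \eqref{eq:good} and Theorem \ref{th:DG}. For (ii), let $T$ be the hitting time of $U':=B(y,r/2)$ and let $h^*(z):=E_z[h(X_T);T<\tau_U]$. Then $h^*\leq h$, with equality in $U'$, and $h^*$ vanishes outside $U$. It is harmonic in $U$ except at the inner boundary of $U'$, where $\mathcal Lh^*\leq0$. Therefore
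\[
h(z)=\sum_\xi G_U(\xi,z)\,e(\xi),\qquad z\in\Cc\cap U',
\]
with $e\geq0$ supported within distance $1$ of $\partial U'$. For such $\xi$ and for $z\in B(y,sr)$, \eqref{eq:Green} with pole $z$ shows that $G_U(\xi,z)/g$ lies between $\log\frac{1-s}{1/2+s}-o(1)$ and $\log\frac{1+s}{1/2-s}+o(1)$. The claim follows.
\end{proof}

\begin{lemma}\label{lem:macro}
Let $O$ be a disc and $K\subset O$ a compact set.
\begin{enumerate}
\item[(i)] Uniformly in $x,z\in\Cc\cap NK$ with $|x-z|/N$ bounded from below,
\[
G_{NO}(x,x)=\gamma_x+g\log\CR(x/N,O)+o(1),\qquad G_{NO}(z,x)=g\,G^O(z/N,x/N)+o(1).
\]
\item[(ii)] There are sets $Z_N$ of exit points such that $H_{NO}(z,Z_N)\to1$ and
\[
\frac{H_{NO}(x,z')}{H_{NO}(z,z')}=\frac{H^O(x/N,\hat z')}{H^O(z/N,\hat z')}+o(1),
\]
uniformly in $x,z\in\Cc\cap NK$ and $z'\in Z_N$. Here $\hat z'$ is the projection of $z'/N$ on $\partial O$.
\end{enumerate}
\end{lemma}

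For planar graphs, an estimate like (ii) was proved in \cite{YY}. The averaged form that we need has a short proof.

\begin{proof}
We first show that, for continuous $\phi$, uniformly in $z\in\Cc\cap NO$,
\begin{equation}\label{eq:harm}
E_z[\phi(X_{\tau_{NO}}/N)]=\int_{\partial O}\phi(\zeta)H^O(z/N,\zeta)\,d\zeta+o(1).
\end{equation}
Let $\xi$ lie on the circle concentric with $O$ of twice its radius, and take $\xi_N\in\Cc$ with $\xi_N/N\to\xi$. The function $\pk_{\xi_N}$ is harmonic in $NO$. On $NO$ and its outer boundary it equals $g\log|\cdot/N-\xi|$ plus a constant plus $o(1)$. This proves \eqref{eq:harm} for $\phi=\log|\cdot-\xi|$ near $\overline O$. On $\partial O$, these functions are the rotations of a function whose nonconstant Fourier coefficients are all nonzero. With the constants they span a dense subspace of $C(\partial O)$, so \eqref{eq:harm} holds in general. Part (i) follows from \eqref{eq:Green} and \eqref{eq:harm}.

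For (ii), let $o$ be the centre of $O$ and choose $o_N\in\Cc$ with $o_N/N\to o$. Sample $z'$ from $H_{NO}(o_N,\cdot)$. Let $h_N$ be the function $H_{NO}(\cdot,z')/H_{NO}(o_N,z')$, rescaled to $O$ and extended by its value at a nearest point of the cluster. By Lemma \ref{lem:small}(ii) and chaining, $h_N$ is locally bounded above and below and asymptotically equicontinuous, uniformly in $z'$. So $(\hat z',h_N)$ has subsequential limits $(\zeta,h)$ in law.

Applying \eqref{eq:harm} in smaller discs shows that $h$ is harmonic. It is positive and $h(o)=1$. By Herglotz's theorem, $h=\int H^O(\cdot,\xi)/H^O(o,\xi)\,\nu(d\xi)$ for a unique probability measure $\nu$ on $\partial O$. Biasing the law of $z'$ by $h_N(x)$ gives the exit law from the point $x$. Hence \eqref{eq:harm} gives
\[
E[h(x)\mid\zeta]=H^O(x,\zeta)/H^O(o,\zeta).
\]
By uniqueness $E[\nu\mid\zeta]=\delta_\zeta$, which forces $\nu=\delta_\zeta$. Therefore $h_N-H^O(\cdot,\hat z')/H^O(o,\hat z')\to0$ locally uniformly, in probability. Since $h_N$ is bounded above and below on $K$, this gives (ii).
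\end{proof}

\subsection{Averaging the weights}

Until the end of Section \ref{sec:UI} we assume \eqref{eq:H}. We write $t=t_N$, $m_N=m_N(t_N)$ and $\pi_N=\pi_{N,t_N}$, and we set $b:=2-\eps/4$. By \eqref{eq:slope}, $t\leq C\log^2N$. So \eqref{eq:good} gives $c\leq a_x\leq C$.

Let $\rho:=N^{\eps/20}$. If $M_x\leq\rho$, then $\gamma_x\geq(1-\eps/20)g\log N-C$ by \eqref{eq:R}. Since $t/\gamma_x=a_x\gamma_x/g$, for such $x$ and large $N$,
\begin{equation}\label{eq:sub}
a_x>2-\eps/3\quad\Longrightarrow\quad w_x\leq gN^{-2+\eps/2}.
\end{equation}
The event $\{0\in\Cc,M_0>\rho\}$ has superpolynomially small probability, and $m_N\geq N^\eps$. With the choice of $A$, this gives $\pi_N([c,2-\eps/3])\to1$, which is the first assertion of Theorem \ref{th:main}.

Fix $\Lambda\geq2$ such that $D\subset B(0,\Lambda/2)$, and let
\[
\Pi_N:=m_N^{-1}\sum_{x\in\Cc}w_x\,\delta_{(x/N,a_x)}.
\]

\begin{lemma}\label{lem:avg}
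Almost surely, the following holds.
\begin{enumerate}
\item[(i)] $\Pi_N(F)-\iint F(x,a)\,dx\,\pi_N(da)\to0$ for all $F\in C_c(\R^2\times[0,\infty))$.
\item[(ii)] For large $N$, for all $\beta\in\{0,b\}$, all integers $0\leq u\leq\log N$ and all $x\in\Z^2\cap B(0,\Lambda N)$,
\[
\sum_{y\in B(x,3Ne^{-u})}\min(1,e^{\beta u}w_y)\leq Ce^{-(2-\beta)u}m_N+N^{\eps/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Define $\tilde w_x,\tilde a_x$ as in \eqref{eq:weights}, with $Q_x$ replaced by $R_\rho(x)-g\log\rho$ and the condition $x\in\Cc$ by $R_\rho(x)<\infty$. These variables depend only on the edges within distance $\rho+1$ of $x$. The derivative of $\log w_x$ in $\gamma_x$ is bounded when $\gamma_x\geq c\log N$. So by \eqref{eq:R}, outside an event of superpolynomially small probability, $\tilde w_x=(1+o(1))w_x$, and $\tilde a_x=(1+o(1))a_x$ if $x\in\Cc$. Both $w_x$ and $\tilde w_x$ lie in $[0,g]$, so $N^2\EE\tilde w_0\sim m_N$, and it suffices to treat the modified variables.

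Split $\Z^2$ into $O(\rho^2)$ classes, within each of which these variables are independent. For a sum $S$ of independent variables in $[0,C]$, Bernstein's inequality gives
\[
\PP\big(|S-\EE S|>\eta\,\EE S+N^{\eps/4}\big)\leq2\exp(-c_\eta N^{\eps/4}).
\]
Apply this in each class to $\tilde w_yF(y/N,\tilde a_y)$, for $F\geq0$ in a countable dense family, and to $\min(1,e^{\beta u}\tilde w_y)$. The additive errors sum to $O(\rho^2N^{\eps/4})=o(N^{\eps/2})$. In the first case the total mean is $m_N$ times a Riemann sum, up to $o(m_N)$. In the second case it is at most $CN^2e^{-2u}e^{\beta u}m_N/N^2$. A union bound and the Borel--Cantelli lemma conclude.
\end{proof}

\section{Identification of the limit: proof of Theorem \ref{th:main}}\label{sec:limit}

Fix an environment for which Theorem \ref{th:QIP} and Section \ref{sec:env} apply, and a subsequence along which $\pi_N\to\pi$.

\subsection{First moment and uniform integrability}

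\begin{lemma}\label{lem:first}
For $x\in\Cc\cap ND$, we have $P(\ell_x\geq t)\leq Cw_x\log N$. If also $|x|\geq N^{\eps/4}$, then $P(\ell_x\geq t)\leq Cw_x\log(\Lambda N/|x|)$. For every closed set $F\subset\overline D$,
\begin{equation}\label{eq:first}
\limsup_{N\to\infty}E[\mu_N(F)]\leq C\int_F\log(\Lambda/|x|)\,dx.
\end{equation}
\end{lemma}

\begin{proof}
The disc $U=B(x,\Lambda N)$ contains $ND$, so
\[
P(\ell_x\geq t)\leq\frac{G_U(0,x)}{G_U(x,x)}\,e^{-t/G_U(x,x)}.
\]
The ratio is at most $1$, and $G_U(x,x)=\gamma_x+O(1)$. With Lemma \ref{lem:small}(i), this gives the first two bounds. Away from the origin, \eqref{eq:first} then follows from Lemma \ref{lem:avg}(i). By Lemma \ref{lem:avg}(ii) with $\beta=0$, the sites with $N^{\eps/4}\leq|x|\leq\eta N$ contribute at most $C\eta^2\log(1/\eta)+o(1)$. The remaining $O(N^{\eps/2})$ sites contribute $o(1)$.
\end{proof}

The next result is proved in Section \ref{sec:UI}.

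\begin{proposition}[Uniform integrability]\label{prop:UI}
Let $K\subset D\setminus\{0\}$ be compact and let $\eta>0$. There are random measures $0\leq\bar\mu_N\leq\mu_N|_K$ and a constant $C'$ such that $\limsup_NE[\mu_N(K)-\bar\mu_N(K)]\leq\eta$ and, for all small enough $\varrho$,
\[
\limsup_{N\to\infty}E\iint_{K\times K}\indic{|x-y|\leq\varrho}\,\mu_N(dx)\,\bar\mu_N(dy)\leq C'\varrho^{2-b}.
\]
\end{proposition}

\subsection{Cutting the trajectory}

A \emph{packing} of a compact set $K\subset D\setminus\{0\}$ is a finite family of discs $O_i$ with disjoint closures contained in $K$, together with concentric discs $O_i''\Subset O_i'\Subset O_i$. An \emph{excursion} of $W$ in $O_i$ starts when $W$ enters $\overline{O_i'}$ and ends when it next leaves $O_i$. Let $\Fc$ be the $\sigma$-algebra generated by the pieces of trajectory outside the excursions, up to the exit from $D$.

Given $\Fc$, the excursions are independent Brownian paths conditioned on their exit points. On $O_i''$, the measure $\Mc^a$ is built from the excursions in $O_i$ alone. So the restrictions of $\Mc^a$ to the discs $O_i''$ are conditionally independent. By Theorem \ref{th:BMC}(ii),
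\begin{equation}\label{eq:condM}
E[\Mc^a(dx)\mid\Fc]=\Psi^i_a(x)\,dx\quad\text{on }O_i'',
\end{equation}
where $\Psi_a^i$ is \eqref{eq:Psi} for the endpoints of the excursions in $O_i$.

Define $\Fc_N$ in the same way for $X$ and the discs $NO_i$. Fix a continuous function $f:\overline D\to[0,1]$ and set
\[
\xi_i^N:=\int_{O_i''}f\,d\mu_N,\qquad V_N:=\sum_iE[\xi_i^N\mid\Fc_N],\qquad V^a:=\sum_i\int_{O_i''}f(x)\Psi_a^i(x)\,dx.
\]
The $\xi_i^N$ are independent given $\Fc_N$.

\begin{lemma}\label{lem:cond}
For a fixed packing, $(X^N,V_N)\to(W,\int V^a\pi(da))$ in distribution.
\end{lemma}

\begin{proof}
Brownian motion crosses each circle of the packing as soon as it hits it, and it leaves $\overline D$ as soon as it hits $\partial D$. By Theorem \ref{th:QIP}, the numbers of excursions and their rescaled endpoints therefore converge jointly with $X^N$.

Fix $O=O_i$, and let $(z_j,z_j')_{j\leq n}$ be the endpoints of the excursions of $X$ in $NO$. Up to an arbitrarily small probability, we may assume that $n$ is bounded. By the strong Markov property, we may also assume that every $z_j'$ belongs to the set $Z_N$ of Lemma \ref{lem:macro}(ii), applied with the compact set $\overline{O_i'}$.

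Let $x\in\Cc\cap NO_i''$ and $G:=G_{NO}(x,x)$. Given $\Fc_N$, the $j$-th excursion visits $x$ with probability
\begin{equation}\label{eq:theta}
\theta_j=\frac{G_{NO}(z_j,x)}{G}\,\frac{H_{NO}(x,z_j')}{H_{NO}(z_j,z_j')}.
\end{equation}
If it does, it spends there an exponential time with mean $G$. By independence,
\[
P(\ell_x\geq t\mid\Fc_N)=\sum_{J\neq\varnothing}\ \prod_{j\in J}\theta_j\prod_{j\notin J}(1-\theta_j)\ e^{-t/G}\sum_{k<|J|}\frac{(t/G)^k}{k!}.
\]
By Lemma \ref{lem:macro}, uniformly in $x$,
\[
\theta_j=(1+o(1))\frac g{\gamma_x}G^O(z_j/N,x/N)\frac{H^O(x/N,\hat z_j')}{H^O(z_j/N,\hat z_j')},
\qquad\frac tG=\frac t{\gamma_x}-a_x\log\CR(x/N,O)+o(1).
\]
Since $t/G\to\infty$, the term $k=|J|-1$ dominates. Since $(g/\gamma_x)(t/\gamma_x)=a_x$, we obtain
\[
P(\ell_x\geq t\mid\Fc_N)=(1+o(1))\,w_x\,\Psi_{a_x}(x/N),
\]
where $\Psi$ is evaluated at the rescaled endpoints. Hence
\[
E[\xi_i^N\mid\Fc_N]=(1+o(1))\int\indic{x\in O_i''}f(x)\Psi_a(x)\,\Pi_N(dx,da).
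\]
The function $\Psi_a(x)$ is jointly continuous in $x\in\overline{O_i''}$, $a$ and the endpoints. Lemma \ref{lem:avg}(i) concludes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $\xi_i\geq0$ be independent given a $\sigma$-algebra $\Gc$, and let $\eta>0$. Split each $\xi_i$ at height $\eta^2$ and bound the conditional variance of the lower parts. This gives
\begin{equation}\label{eq:LLN}
E\Big|\sum_i\big(\xi_i-E[\xi_i\mid\Gc]\big)\Big|\leq\eta\Big(E\sum_i\xi_i\Big)^{1/2}+2\sum_iE[\xi_i;\xi_i>\eta^2].
\end{equation}

Choose a compact set $K\subset D\setminus\{0\}$ whose interior fills almost all of $D$. By Vitali's covering theorem, we can do this so that for every $\varrho>0$ there is a packing of $K$, by discs of diameter at most $\varrho$, with
\[
\int_{\overline D\setminus\bigcup_iO_i''}\log(\Lambda/|x|)\,dx\leq\eta .
\]
Take $\bar\mu_N$ from Proposition \ref{prop:UI}. Then
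\[
\xi_i^N\indic{\xi_i^N>\eta^2}\leq(\mu_N-\bar\mu_N)(O_i'')+\eta^{-2}\mu_N(O_i'')\,\bar\mu_N(O_i'').
\]
With \eqref{eq:first} and \eqref{eq:LLN}, it follows that for small $\varrho$,
\[
\limsup_{N\to\infty}E|\mu_N(f)-V_N|\leq C\eta+2C'\eta^{-2}\varrho^{2-b}.
\]
On the Brownian side, \eqref{eq:condM}, \eqref{eq:LLN} and Theorem \ref{th:BMC}(i) give, uniformly in $a\in(0,2)$,
\[
E|\Mc^a(f)-V^a|\leq C\eta+2E\Big[\Mc^a(D);\ \sup_x\Mc^a(B(x,\varrho))>\eta^2\Big].
\]
The last expectation is bounded in $a$, and it tends to $0$ with $\varrho$ because $\Mc^a$ has no atom. By dominated convergence, its integral against $\pi$ also tends to $0$.

Thus, for $\varrho$ small, the pairs $(\mu_N(f),V_N)$ and $(\int\Mc^a(f)\pi(da),\int V^a\pi(da))$ are each within $C\eta$ in $L^1$, for large $N$. Here $C$ does not depend on $\eta$. By Lemma \ref{lem:cond},
\[
(X^N,\mu_N(f))\longrightarrow\Big(W,\int\Mc^a(f)\,\pi(da)\Big)
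\]
in distribution. As $f$ is arbitrary, this proves the theorem.
\end{proof}

\section{Uniform integrability: proof of Proposition \ref{prop:UI}}\label{sec:UI}

Fix $\sigma\in(0,1)$ such that $(1+\sigma)^2(2-\eps/3)<b$. Then fix $\sigma'\in(0,\sigma)$ so small that
\begin{equation}\label{eq:Delta}
\Delta:=1-\sigma'-\frac{1+\sigma'}{1+\sigma/2}>\frac{\sigma/2}{1+\sigma}.
\end{equation}
This is possible because the inequality is strict at $\sigma'=0$. Finally, fix $L$ such that the factor in Lemma \ref{lem:small}(ii), with $s=e^{-L}$, is at most $1+\sigma'/2$ for large $N$.

Write $r_u:=Ne^{-u}$. We call an integer $u$ \emph{admissible} if $u\geq u_0$ and $r_u\geq N^{\eps/5}$. The integer $u_0$ will be large, and in particular $e^{-u_0}$ will be less than half the distance from $K$ to $\partial D\cup\{0\}$.

For $y\in\Cc\cap NK$ and admissible $u$, consider the excursions that start when $X$ enters $B(y,r_{u+L})$ and end when it next leaves $B(y,r_u)$. Let $T_u(y)$ be their number before the exit from $ND$. Let $\Gc_u(y)$ be generated by the other pieces of trajectory, including their holding times. Then $T_u(y)$ is $\Gc_u(y)$-measurable, and so is $\ell_x$ for $x\notin B(y,r_u)$.

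\begin{lemma}\label{lem:exc}
For $u_0$ and $N$ large enough, uniformly in $y\in\Cc\cap NK$, admissible $u$ and $\xi\in[0,1]$,
\begin{gather}
P(\ell_y\geq t\mid\Gc_u(y))\leq Cw_y\,T_u(y)\exp\Big(\xi a_yu+\frac{(1+\sigma')L}{(1+\xi)u}\,T_u(y)\Big),\label{eq:condbound}\\
P(T_u(y)\geq n)\leq C\exp\Big(-\frac{(1-\sigma')L}{u}\,n\Big),\qquad n\geq1.\label{eq:tail}
\end{gather}
The constant $C$ does not depend on $u_0$.
\end{lemma}

\begin{proof}
Let $G:=G_{B(y,r_u)}(y,y)=\gamma_y-gu+o(1)$. By admissibility, $G\geq c\log N$. Given $\Gc_u(y)$, the excursions are independent. By the analogue of \eqref{eq:theta} and Lemma \ref{lem:small}, each visits $y$ with a probability $\theta\leq(1+\sigma'/2)(gL+o(1))/G$.

A Bernoulli variable with parameter $\theta$ is dominated by a Poisson variable with parameter $-\log(1-\theta)$. Hence $\ell_y/G$ is conditionally dominated by a sum of standard exponential variables, whose number is Poisson with mean
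\[
\nu:=(1+\sigma')\,gL\,T_u(y)/G.
\]
For any $\beta\in(0,1)$, the density of this sum at $s>0$ is
\[
e^{-\nu-s}\sum_{k\geq1}\frac{\nu^ks^{k-1}}{k!\,(k-1)!}\leq\nu e^{-\nu-s+2\sqrt{\nu s}}\leq\nu\exp\Big(-\beta s+\frac{\beta\nu}{1-\beta}\Big).
\]
Take $\beta:=G/(G+(1+\xi)gu)$, which is bounded from below, and integrate over $s\geq t/G$. We have
\[
\frac{\beta\nu}{1-\beta}=\frac{(1+\sigma')L\,T_u(y)}{(1+\xi)u},\qquad\frac{\beta t}G=\frac t{\gamma_y+\xi gu+o(1)}\geq\frac t{\gamma_y}-\xi a_yu-o(1).
\]
Also $\nu/\beta\leq CT_u(y)\,g/\gamma_y$, by \eqref{eq:good}. This proves \eqref{eq:condbound}.

For \eqref{eq:tail}, apply optional stopping to $\pk_y(X)$. After each excursion, the walk leaves $B(y,\Lambda N)\supset ND$ before it returns to $B(y,r_{u+L})$ with probability
\[
\frac{L+o(1)}{u+L+\log\Lambda+o(1)}\geq\frac{(1-\sigma')L}u,
\]
provided $u_0$ is large. The strong Markov property concludes.
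\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:UI}]
Call $y\in\Cc\cap NK$ \emph{good} if $a_y\leq2-\eps/3$ and, for all admissible $u$,
\[
T_u(y)\leq n_u(y):=(1+\sigma)\,a_yu^2/L.
\]
Let $\bar\mu_N$ be the restriction of $\mu_N$ to the rescaled good sites.

\emph{Cost of the truncation.} By \eqref{eq:sub} and Lemma \ref{lem:first}, the sites with $a_y>2-\eps/3$ contribute $o(1)$ to $E\mu_N(K)$. For the other sites, use \eqref{eq:condbound} with $\xi=\sigma/2$, together with \eqref{eq:tail}:
\begin{align*}
P\big(\ell_y\geq t,\ T_u(y)>n_u(y)\big)&\leq Cw_y\,e^{\sigma a_yu/2}\sum_{n>n_u(y)}n\,e^{-\Delta Ln/u}\\
&\leq Cw_y\,u^3\exp\Big(-a_yu\big((1+\sigma)\Delta-\sigma/2\big)\Big).
\end{align*}
By \eqref{eq:Delta} and $a_y\geq c$, this is at most $Cw_ye^{-cu}$. Summing over $u$ and $y$, and using Lemma \ref{lem:avg}(i), we get
\[
\limsup_{N\to\infty}E[\mu_N(K)-\bar\mu_N(K)]\leq Ce^{-cu_0}.
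\]
Fix $u_0$ so that this is at most $\eta$.

\emph{Pairs of sites.} Let $\varrho\leq e^{-u_0}$ and $x,y\in\Cc\cap NK$ with $3N^{\eps/5}\leq|x-y|\leq\varrho N$. The integer $u$ defined by $r_u\leq|x-y|<er_u$ is admissible, and $u\geq\log(1/\varrho)$. The events $\{\ell_x\geq t\}$ and $\{T_u(y)\leq n_u(y)\}$ belong to $\Gc_u(y)$. Use \eqref{eq:condbound} with $\xi=0$, and the fact that a conditional probability is at most $1$. By the choice of $\sigma$,
\[
P(\ell_x\geq t,\ \ell_y\geq t,\ y\text{ is good})\leq C\,P(\ell_x\geq t)\,\min(1,e^{bu}w_y).
\]
Sum over $y$ with Lemma \ref{lem:avg}(ii). For the $O(N^{2\eps/5})$ sites $y$ closer to $x$, bound the probability by $P(\ell_x\geq t)$. The expected double integral in the proposition is then at most
\[
\frac{C\,E\mu_N(K)}{m_N}\Big(N^{2\eps/5}+\sum_{\log(1/\varrho)\leq u\leq\log N}\big(e^{-(2-b)u}m_N+N^{\eps/2}\big)\Big).
\]
Since $m_N\geq N^\eps$, this is at most $C'\varrho^{2-b}+o(1)$.
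\end{proof}

\section{The two phases: proofs of Theorem \ref{th:max} and Corollary \ref{cor:phases}}\label{sec:max}

We first estimate $m_N(t)$ for $t=ag\log^2N$. Write $Q_0=qg\log N$. For $q$ in a compact subset of $(-1,\infty)$,
\begin{equation}\label{eq:wq}
w_0=N^{-a/(1+q)+o(1)},\qquad a_0=a/(1+q)^2.
\end{equation}
The values $\gamma_0>A\log N$ contribute at most $gN^{-8}$ to $m_N(t)$. For fixed $\eta>0$, the event $q<-\eta$ has superpolynomially small probability, by \eqref{eq:R}. For $s>0$, the definition of $a_c$ gives $\PP(0\in\Cc,q>s)\leq N^{-a_cs+o(1)}$.

Cutting the range of $q$ into short intervals gives the upper bound below. Restricting to bounded $Q_0$ gives the lower bound:
\begin{equation}\label{eq:mN}
N^{2-a+o(1)}\leq m_N(ag\log^2N)\leq N^{2-I(a)+o(1)},
\end{equation}
where
\[
I(a):=\min_{q\geq0}\Big(a_cq+\frac a{1+q}\Big)=\begin{cases}a&\text{if }a\leq a_c,\\2\sqrt{aa_c}-a_c&\text{if }a>a_c.\end{cases}
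\]
The function $I$ is strictly increasing and $I(a_*)=2$. For $a>a_c$, the unique minimiser is $q_*:=\sqrt{a/a_c}-1$.

\begin{proof}[Proof of Corollary \ref{cor:phases}]
(i) On $\{0\in\Cc,q\geq-1/2\}$,
\[
N^a(\log N)\,w_0=\frac1{1+q}\exp\Big(\frac{aQ_0}{g(1+q)}\Big)\leq2e^{aQ_0/g}.
\]
The left-hand side converges to $e^{aQ_0/g}$, which is integrable because $a<a_c$. Also $a_0\to a$, and the event $q<-1/2$ is negligible. By dominated convergence,
\[
m_N(t_N)\sim\frac{N^{2-a}}{\log N}\,\EE[e^{aQ_0/g};0\in\Cc]\qquad\text{and}\qquad\pi_{N,t_N}\to\delta_a.
\]
Theorem \ref{th:main} applies and gives the claim.

(ii) Let $s_k\to\infty$ realise the lower limit in \eqref{eq:ac}, and take $N=\lfloor e^{s_k/(gq_*)}\rfloor$. Along this sequence,
\[
\PP(0\in\Cc,q>q_*)\geq N^{-a_cq_*+o(1)}.
\]
This holds for all $N$ if the lower limit is a limit. By \eqref{eq:wq}, the upper bound in \eqref{eq:mN} is then attained, and \eqref{eq:H} holds because $I(a)<2$. By uniqueness of the minimiser, the values $|q-q_*|>\eta$ contribute at most $N^{2-I(a)-c_\eta}$ to $m_N(t_N)$. Since $a/(1+q_*)^2=a_c$, we get $\pi_{N,t_N}\to\delta_{a_c}$. Theorem \ref{th:main} applies again.
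\end{proof}

\begin{proof}[Proof of Theorem \ref{th:max}]
By \eqref{eq:mN}, all limit points of $t_N^*/(g\log^2N)$ lie in $[2,a_*]$. If $a_c<2$ and $a\in(a_c,a_*)$, we have just seen that $m_N(ag\log^2N)>1$ for infinitely many $N$. So the upper limit is $a_*$.

Let $\theta\in(0,1)$. By \eqref{eq:slope} with $t=\theta t_N^*$ and $t'=t_N^*$, the levels $\theta t_N^*$ satisfy \eqref{eq:H} for large $N$. By Theorem \ref{th:BMC}(i) and Fubini's theorem, every limit in Theorem \ref{th:main} has positive mass almost surely. Hence $P(\max_x\ell_x\geq\theta t_N^*)\to1$.

For the upper bound, fix $\eta>0$ and a small $\delta>0$. Define $t_N\leq t_N^*$ by $m_N(t_N)=N^\delta$. By \eqref{eq:slope}, $t_N^*-t_N\leq2A\delta\log^2N$, so these levels satisfy \eqref{eq:H}. By Lemma \ref{lem:avg}(i), the corresponding weights $w_x$ sum to at most $CN^\delta$ over $ND$.

By \eqref{eq:good}, raising the level from $t_N$ to $(1+\eta)t_N^*$ multiplies each weight by at most $N^{-c\eta}$, with $c$ independent of $\delta$. The first bound of Lemma \ref{lem:first} only uses \eqref{eq:good} and $t\leq C\log^2N$, so it holds at this level. Therefore
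\[
P\big(\max_x\ell_x\geq(1+\eta)t_N^*\big)\leq CN^{\delta-c\eta}\log N,
\]
which tends to zero if $\delta<c\eta$. It remains to let $\theta\uparrow1$ and $\eta\downarrow0$ along sequences.
\end{proof}

\appendix

\section{Tail of the resistance: proof of Proposition \ref{prop:ac}}\label{app}

This appendix uses only Theorem \ref{th:DG}, \eqref{eq:Green} and \eqref{eq:R}, except in its last paragraph. For a large integer $n$, put $\rho:=n^{2+2/\alpha}$, so that
\begin{equation}\label{eq:Mn}
\PP(0\in\Cc,\,M_0>\rho)\leq Ce^{-n^2/C}.
\end{equation}

\begin{proof}[Proof of (i) and (ii)]
The duals of the closed edges form a subcritical percolation. We consider two events.

Let $E_1$ be the event that every dual circuit around $0$ of length $k\geq n$ crosses at least $\beta k$ open edges. By \cite[Proposition 5.8]{Kesten}, there is $\beta>0$ such that the following has probability at most $Ce^{-ck}$: some self-avoiding dual path of length $k$ from a given vertex crosses fewer than $\beta k$ open edges. Summing over $k$ and over the at most $k$ possible crossing points of the positive axis gives $\PP(E_1^c)\leq Ce^{-c_1n}$.

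Let $S$ be the set of faces that can be reached, by crossing closed edges only, from one of the faces $[j,j+1]\times[0,1]$, $0\leq j<n$. Exploring these dual clusters one at a time shows that $|S|$ is dominated by a sum of $n$ i.i.d.\ subcritical cluster sizes. These have an exponential moment \cite{Grimmett}. So for some $C_1$, the event $E_2:=\{|S|\leq C_1n\}$ satisfies $\PP(E_2^c)\leq e^{-c_2n}$.

When $p$ is close to $1$, we may take $\beta=1/2$ and $C_1=2$, and then $c_1,c_2\to\infty$ as $p\to1$. Indeed, a given dual path of length $k$ crosses at least $k/2$ closed edges with probability at most $2^k(1-p)^{k/2}$, and a dual cluster has $k$ faces with probability at most $C^k(1-p)^{k-1}$. When $p=1$, both events are certain.

We claim that on $E_1\cap E_2\cap\{0\in\Cc\}$,
\begin{equation}\label{eq:Rbound}
R_\rho(0)\leq4C_1n/\lambda+C\log n.
\end{equation}
Let $V:=G_{B(0,\rho)}(\cdot,0)$ be the potential of the unit current from $0$. No edge carries a current greater than $1$, so $V$ changes by at most $1/\lambda$ along an open edge.

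The union of the closed squares in $S$ is connected. So each component of its complement has a connected boundary, and this boundary consists of open edges. Take an open path from $0$ to infinity, and replace its passages through the bounded components by arcs of their boundaries. Then follow the boundary of the unbounded component. This yields an open path from $0$ to a point at distance at least $n$, using only sides of squares of $S$. After erasing loops it has at most $4C_1n$ edges.

Set $v_0:=V(0)-4C_1n/\lambda$ and $A_v:=\{x\in\Cc:V(x)>v\}$. For $0<v<v_0$, the set $A_v$ contains this path, and it is connected by the maximum principle. We now use the isoperimetric method of \cite{LMS}. The exterior boundary of $A_v$ is a dual circuit around $0$ of length at least $\max(n,|A_v|^{1/2})$. On $E_1$, at least $\beta|A_v|^{1/2}$ open edges therefore leave $A_v$.

The currents through the open edges leaving $A_v$ are nonnegative and sum to $1$. So along at least half of them, $V$ drops by at most $2/(\lambda\beta|A_v|^{1/2})$. Lowering $v$ by this amount either makes it nonpositive or adds at least $\beta|A_v|^{1/2}/8$ sites to $A_v$. By iteration, $|A_v|$ at least doubles each time $v$ decreases by a constant depending only on $\lambda$ and $\beta$. Since $|A_v|\leq C\rho^2$ for $v>0$, we get $v_0\leq C\log\rho$. This is \eqref{eq:Rbound}.

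By \eqref{eq:R}, \eqref{eq:Mn} and \eqref{eq:Rbound},
\[
a_c\geq\frac{g\lambda\min(c_1,c_2)}{4C_1},
\]
and $a_c=\infty$ if $p=1$. Rayleigh monotonicity gives $g\geq1/(2\pi)$, the value for unit conductances. This proves (i) and (ii).
\end{proof}

\begin{proof}[Proof of (iii)]
Require that the $n$ edges from $(0,0)$ to $(n,0)$ have conductance $\lambda$, and that the $2n+1$ other edges at $(0,0),\dots,(n-1,0)$ are closed. Require also that $(n,0)$ is connected to infinity within the half-plane $\{x_1\geq n\}$. This event has probability at least $c\,8^{-3n}$, and on it $0\in\Cc$ and $R_\rho(0)\geq n/\lambda$. By \eqref{eq:R} and \eqref{eq:Mn},
\[
\PP(0\in\Cc,\,Q_0>s)\geq e^{-(3\lambda\log8+o(1))s}\qquad\text{as }s\to\infty.
\]
By Rayleigh monotonicity, $g$ is at most its value for Bernoulli percolation with parameter $3/4$. So $a':=3g\lambda\log8<2$ for small $\lambda$, and $a_c\leq a'$.

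This tail bound holds for all large $s$. For $a>a'$, take $q=\sqrt{a/a'}-1$ in \eqref{eq:wq}. We obtain $m_N(ag\log^2N)\geq N^{2+a'-2\sqrt{aa'}+o(1)}$ along the full sequence. Therefore
\[
\liminf_{N\to\infty}\frac{t_N^*}{g\log^2N}\geq\frac{(2+a')^2}{4a'}>2.\qedhere
\]
\end{proof}

\end{document}
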